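# The K(π,1) problem for double affine Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the complement of the reflection arrangement of every elliptic root system is aspherical. Hence the regular orbit space of a double affine Weyl group is a classifying space for the double affine Artin group, and the discriminant complements of the simple elliptic singularities are K(π,1) spaces. The proof is Morse theory on a space of Bridgeland stability conditions.

## 1. Introduction

Ion and Sahi [IS1, IS2] gave Coxeter-type presentations of the double affine Artin groups, which underlie Cherednik's algebras. One motivation was Saito's problem of describing the fundamental group of the discriminant complement of a simple elliptic singularity. We show that these groups determine the whole homotopy type of the spaces they come from.

Let Φ be a finite irreducible reduced crystallographic root system, and let 𝔥 be the complexification of its span. An *elliptic reflection arrangement* is a locally finite family of hyperplanes
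$$\{p\in\mathfrak h:(\alpha,p)=c\},\qquad \alpha\in\Phi,\quad c\in\Lambda_\alpha\subset\mathbb C,$$
that is stable under the reflection in each of its members, with no $\Lambda_\alpha$ contained in a real affine line. Every elliptic root system in the sense of Saito [Sa1] gives one, once its radical is identified with ℂ.

**Theorem A.** *The complement of every elliptic reflection arrangement is aspherical.*

Let $W$ be an irreducible affine Weyl group with $n+1$ simple reflections. The double affine Weyl group $\widetilde W$ is the semidirect product of $W$ with the affine root lattice. It acts freely on the complement 𝒳 of its reflection hyperplanes in the complexified open Tits cone. The double affine Artin group is $\mathcal A=\pi_1(\mathcal X/\widetilde W)$; see [vdL] and [I, §3] for the comparison with Cherednik's definition.

**Corollary B.** *The space $\mathcal X/\widetilde W$ is a $K(\mathcal A,1)$. The group 𝒜 is torsion-free, has cohomological dimension $n+1$, and has centre $\langle X_\delta\rangle\cong\mathbb Z$.*

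**Corollary C.** *For the simple elliptic singularities $\widetilde E_6,\widetilde E_7,\widetilde E_8$, the complement of the discriminant in the semi-universal deformation is aspherical.*

**Theorem D.** *For the derived category of sheaves supported on a Kodaira fibre of affine ADE type, the component $\mathrm{Stab}^\circ$ of normalized stability conditions defined in §3 is contractible.*

### Previous results

Deligne [D] proved asphericity for finite Coxeter arrangements, and hence for the simple singularities. Paolini and Salvetti [PS] proved it for affine Coxeter arrangements. There has been much progress for other Coxeter groups, for example [HP], but double affine Weyl groups are not Coxeter groups.

In the elliptic case, asphericity was known when configuration-space fibrations are available, as in type A (see [BD]). Cell models [DP] and coverings by stability spaces [Ro] were also known. To my knowledge the problem was open in general, and in particular for $E_6,E_7,E_8,F_4$. Saito [Sa2] suggested, from the failure of cancellation in elliptic Artin monoids, that the orbit spaces may have nontrivial higher homotopy groups. Theorem A shows that they do not.

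Theorem A implies the asphericity theorem of [PS], because an affine arrangement complement is a homotopy retract of an elliptic one. Our proof uses neither [D] nor [PS].

### Method and credits

Points of the universal cover determine stability conditions on a 2-Calabi–Yau category. We fix an object $E$ and show that the open sets on which all phases of $E$ exceed θ have the same homology for all half-integers θ ≤ 0. The Morse function comes from the Harder–Narasimhan (HN) polygon of $E$, measured in an infinitesimally tilted direction. The tilt makes the local root systems finite and keeps the critical values well ordered.

Contracting a stability space by using the phases of a fixed object is an idea of Bayer and Bridgeland [BB]. Polytopes of quotient objects appear in [BKT], and related convex functions for braid groups appear in [PP]. I also recall, but could not confirm, a 2026 announcement by OpenAI on the K(π,1) conjecture for Artin groups, with heights built from cohomological layers of spherical twists. That recollection influenced the choice of height here; no result from it is used.

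## 2. Reduction to simply laced lattices

For simply laced Φ put
$$\Gamma=\mathbb Z\Phi\oplus\Gamma_0,\qquad \Gamma_0=\mathbb Z\delta\oplus\mathbb Z\delta'.$$
Give Γ the even semidefinite form with radical $\Gamma_0$. Its *roots* are the elements of $\Delta=\Phi+\Gamma_0=\{v:(v,v)=2\}$.

Call $Z=x+iy\in\mathrm{Hom}(\Gamma,\mathbb C)$ *normalized* if $Z(\delta)=1$ and $Z(\delta')=i$. Let $M$ be the space of normalized $Z$ that vanish on no root. It is the arrangement complement for $\Lambda_\alpha=\mathbb Z[i]$.

A *folding* is an isometry $g$ of Γ of finite order that fixes $\Gamma_0$ pointwise and satisfies:

* **(G1)** No root vanishes on all $g$-invariant normalized $Z$.
* **(G2)** If a root α is nonconstant on these $Z$, then each $g^k\alpha$ is orthogonal to α or congruent to α modulo $\Gamma_0$.

The identity is a folding. Write $M_g\subset M$ for the fixed locus.

**Theorem 2.1.** *For every folding $g$, the space $M_g$ is aspherical.*

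*Proof that Theorem 2.1 implies Theorem A.* In rank one the complement is a punctured plane, so assume the rank is at least two. Choose the origin on one hyperplane for each simple root. Then $\Lambda_\alpha=-\Lambda_\alpha$ contains 0 and depends only on the length of α. Stability under reflections gives
$$\Lambda_\beta-(\beta,\alpha^\vee)\Lambda_\alpha\subset\Lambda_\beta .$$
So $\Lambda_\beta$ is a lattice whenever β lies in a system of type $A_2$. An ℝ-linear automorphism of ℂ does not change the topology. This settles the simply laced case, with $g=1$.

For the other types, write $\Lambda_\ell,\Lambda_s$ for the sets attached to long and short roots. Then $r\Lambda_s\subset\Lambda_\ell\subset\Lambda_s$, where $r$ is the lacing number. We use foldings induced by affine maps $p\mapsto p_0+w(p-p_0)$ of a simply laced 𝔥. Here $w$ is an automorphism of the root system and $p_0-wp_0$ is a $\mathbb Z[i]$-combination of weights.

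*Types $B_n$ and $C_n$.* Both use the hyperplanes of $B_n$. We may assume $\Lambda_\ell$ is a lattice. This is automatic if $n\ge3$. If $n=2$, then $\Lambda_\ell$ is a union of cosets of $2\langle\Lambda_s\rangle$ in the lattice $\langle\Lambda_s\rangle$. If it is not a subgroup, it generates that lattice. In that case $\Lambda_s$ is a lattice, and we exchange the two lengths.

So let $\Lambda_\ell=\mathbb Z[i]$. Then $\Lambda_s$ is a union of distinct cosets $t_a+\mathbb Z[i]$, $1\le a\le m$, with $2t_a\in\mathbb Z[i]$. Take $D_{n+m}$, let $w$ change the last $m$ signs, and put $p_0=(0,\dots,0,t_1,\dots,t_m)$.

*Types $F_4$ and $G_2$.* If $\Lambda_s=\Lambda_\ell$, use the diagram automorphism of $E_6$, or triality of $D_4$, with $p_0=0$. The case $\Lambda_\ell=r\Lambda_s$ is the same case for the dual root system. Otherwise we may take $\Lambda_\ell=\mathbb Z[i]$ and $\Lambda_s=\mathbb Z+\frac ir\mathbb Z$.

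* For $F_4$, take $E_7$ with Bourbaki's numbering, $w=s_2s_5s_7$ and $p_0=\frac i4(\alpha_2+\alpha_5+\alpha_7)$. Each long restricted root comes from one root, which has value 0 at $p_0$. Each short one comes from four roots, with values $0,0,\pm i/2$.
* For $G_2$, take $E_6\supset A_2^3$ and $p_0=\frac i3(0,\rho,\rho)$. Let $w=(1,c,c^{-1})$, where $c$ is a Coxeter element of $A_2$. The factors are identified so that the remaining roots are $(3,3,3)$ and its dual. Each long restricted root comes from one root, with value 0. Each short one comes from nine roots, whose values cover $\frac i3\mathbb Z/i\mathbb Z$.

In every case, the roots restricting to zero have values outside $\mathbb Z[i]$ at $p_0$, and the other roots satisfy $(\alpha,w^k\alpha)\in\{0,2\}$. This gives (G1) and (G2). ∎

## 3. Stability conditions

Choose a relatively minimal smooth projective elliptic surface with a non-multiple fibre $C=\sum m_iC_i$ of the affine type of Φ. Let 𝒯 be the bounded derived category of coherent sheaves supported on $C$. Serre duality gives
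$$\mathrm{Hom}(A,B[k])\cong\mathrm{Hom}(B,A[2-k])^*.$$
The classes $(c_1,\chi)$ form the lattice Γ, with $\delta=-[\mathcal O_{\rm pt}]$ and $\delta'=(C,0)$. The Euler form is the form on Γ.

We use stability conditions $\sigma=(Z,\mathcal P)$ with the support property [Br1, Br2]. We write $E_{\le\theta}$ for the HN quotient of $E$ with phases at most θ. Each normalized $Z$ with all $y(C_i)>0$ defines a *slope stability condition*, whose heart is the category of sheaves. All $\mathcal O_{C_i}(k)$ are stable for it.

A stable object $A$ satisfies $(A,A)=2-\mathrm{ext}^1(A,A)$, so its class lies in $\Delta\cup\Gamma_0$. On this set there is a bound $\|v\|\le c|Z(v)|$, locally uniformly in $Z\in M$. By the deformation theorem, as in [Br2, §8], the stability conditions over $M$ therefore form a covering space of $M$. Let $\mathrm{Stab}^\circ$ be the component containing the slope stability conditions.

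We use the standard wall and chamber theory of [Br2, §9]. In particular, semistability is a closed condition, and:

**(L)** If $A\in\mathcal P_\sigma(\phi)$ and $\sigma'$ is sufficiently near σ, then all $\sigma'$-stable factors of $A$ lie in $\mathcal P_\sigma(\phi)$ and have $\sigma'$-phase near φ.

**Lemma 3.1.** *Fix θ and put $\ell_\sigma=\mathrm{Im}(e^{-i\pi\theta}Z_\sigma)$.*

1. *For each $E$, the function $\ell_\sigma(E_{\le\theta})$ is continuous in σ.*
2. *Suppose that on a connected set of stability conditions the sign of $\ell_\sigma(v)$ is constant for each $v\in\Delta\cup\Gamma_0$. Then $\mathcal P(\theta)$ and $\mathcal P((\theta,\theta+1))$ are constant on that set.*

*Proof.* Apply (L) to each HN factor. In (1), a factor of phase θ contributes an amount tending to zero. In (2), the nearby stable factors of an object of phase θ still have $\ell=0$, so they still have phase θ. ∎

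The next fact is familiar for K3 surfaces. We include the argument.

**Lemma 3.2.** *For each $\sigma\in\mathrm{Stab}^\circ$, every root is the class of a σ-semistable object.*

*Proof.* Enlarge $\mathrm{Stab}^\circ$ by the action of $\widetilde{GL}{}_2^+(\mathbb R)$. At a generic point of a wall, the classes aligned in the relevant phase φ form a lattice of rank two. Distinct spherical stable objects of phase φ pair nonpositively, so there are at most two of them.

A semistable object $A$ with $\mathrm{Ext}^1(A,A)=0$ has only spherical stable factors. Indeed, take a stable subobject and the largest subobject $A'$ built from copies of it. Then $\mathrm{Hom}(A',A/A')=0$. By Mukai's lemma [HMS, §2], neither $A'$ nor $A/A'$ has self-extensions, and we conclude by induction.

Suppose there are two spherical stable objects $S_1,S_2$, and put $r=\mathrm{ext}^1(S_2,S_1)\le2$. Every root $a[S_1]+b[S_2]$ with $a,b\ge0$ is represented by a stable object on both sides of the wall. On the side where $S_1$ has the smaller phase, take the extension of $S_2^b$ by $S_1^a$ given by the indecomposable representation of the $r$-Kronecker quiver. Its subobjects in $\mathcal P(\phi)$ correspond to subrepresentations, so it is stable. The other side is symmetric.

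Hence a root represented in one chamber is represented everywhere. Such roots include all $\pm[\mathcal O_{C_i}(k)]$. If α and β are independent roots of this kind with $(\alpha,\beta)<0$, apply the previous paragraph at a generic point where $Z(\alpha)/Z(\beta)>0$. It shows that $s_\alpha\beta$ is also of this kind. These operations produce every root. ∎

We also need a theorem of Brav and Thomas [BT, Proposition 3.1].

**(BT)** Let $S_j$ be an ADE configuration of 2-spherical objects, and let $S=\bigoplus S_j$. If a positive braid $\gamma\ne1$ has $k$ Garside factors, then the corresponding product of twists satisfies $\mathrm{Hom}(S,T_\gamma S[k+2])\ne0$.

## 4. Strata and heights

Fix a folding $g$. Let $\widetilde M$ be the universal cover of $M_g$, with a lift $\widetilde M\to\mathrm{Stab}^\circ$. Fix an object $E$ generating 𝒯 as a thick subcategory, and put
$$U_\theta=\{\sigma\in\widetilde M: E\in\mathcal P_\sigma(>\theta)\}.$$
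These open sets exhaust $\widetilde M$ as $\theta\to-\infty$.

Let $X$ and $Y$ be the affine spaces of real and imaginary parts of invariant normalized $Z$. Both are modelled on the Euclidean space $V$ of invariant real functionals that kill $\Gamma_0$. Put $X_t=X+tY$. It consists of the invariant functionals $z$ with $z(\delta)=1$ and $z(\delta')=t$.

### Strata

The hyperplanes $y(\alpha)=0$ divide $Y$ into a locally finite family of relatively open facets $G$. Let $\Delta_G$ be the set of roots vanishing on $G$. The hyperplanes $x(\alpha)=0$, $\alpha\in\Delta_G$, divide $X$ into open regions $R$. The convex sets $R\times G$ partition $M_g$.

A *stratum* $D$ is a lift of some $R\times G$ to $\widetilde M$. Put
$$\Delta_D^+=\{\alpha\in\Delta_G:x(\alpha)>0\text{ on }R\}.$$
Write $D\le D'$ if $D'\subset\overline D$. We identify posets with their order complexes.

An open set $N$ that meets each stratum in a convex set is weakly equivalent to the poset of strata it meets. Indeed, the part of $N$ in the strata $\le D$ is star-shaped about any point of $N\cap D$, so McCord's theorem [M] applies. The same holds for open subsets of $Y$ and facets.

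By Lemma 3.1, $U_0$ is a union of strata. Let Σ be their poset, so that $U_0\simeq\Sigma$.

### Heights

Let $D\in\Sigma$. The heart $\mathcal P((0,1])$ and its object $E_{\le1}$ are constant on $D$. For $x+iy\in D$ and $t\in\mathbb R$, put $z=x+ty$ and define $\theta\in(0,1)$ by $t=-\cot\pi\theta$.

On a semistable object of phase $\phi\in(0,1]$, the sign of $z$ is that of $\theta-\phi$. So the quotients of $E_{\le1}$ that maximize $z$ are exactly
$$E_{\le\theta}/T,\qquad T\subset E_{\le\theta},\quad T\in\mathcal P(\theta).\tag{1}$$
Let $\mathcal V_D$ be the set of their classes, as the point of $D$ and the number $t$ vary. It contains 0, and its other elements have $y>0$ on $G$.

*The set $\mathcal V_D$ is finite.* Differences of points of $G$ preserve $R$, so we may fix $y\in G$. The stable factors of the objects (1) have $y>0$, and their total $y$-value is at most $y(E_{\le1})$. This leaves finitely many classes modulo $\mathbb Z\delta$. Since $z(\delta)=1$, each coset contains at most one maximizing class.

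Define
$$h_D(z)=\max_{v\in\mathcal V_D}z(v),\qquad \Pi_D=\{z:z(\alpha)\ge0\text{ for all }\alpha\in\Delta_D^+\}.$$
When $z(\delta)=1$, finitely many of these inequalities suffice, and $\Pi_D\cap X_t=\overline R+ty$. By (1) and Lemma 3.1(1),
$$D\le D'\ \Longrightarrow\ \Pi_{D'}\subset\Pi_D\ \text{ and }\ h_D=h_{D'}\text{ on }\Pi_{D'}.\tag{2}$$

**Lemma 4.1.** *There is an integer $N>0$ with the following property. For every $D\in\Sigma$ there are $c,k\in\frac1N\mathbb Z_{\ge0}$ such that the minimum of $h_D$ on $\Pi_D\cap X_t$ is $c+tk$ for all small $t>0$. Moreover, $c=k=0$ if and only if $D$ meets $U_{1/2}$.*

*Proof.* By linear programming duality, the minimum is the maximum of $x(m)+ty(m)$ over the vectors
$$m=\sum_{v\in\mathcal V_D}c_vv-\sum_{\alpha\in\Delta_D^+}\lambda_\alpha\alpha,\qquad c_v,\lambda_\alpha\ge0,\quad\sum c_v=1,$$
that are killed by $V$. For small $t>0$ a single rational $m$ is optimal. So $c=x(m)$ and $k=y(m)$ are rational. We have $k=\sum c_vy(v)\ge0$ for $y\in G$, and $c\ge0$ because $h_D\ge0$.

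To bound denominators, take $t$ small and irrational. By (2), $h_D$ is the restriction of $h_{D_0}$ for some $D_0\le D$ with open facet, and $\Pi_{D_0}\supset X_t$. By (1), classes that are optimal for $h_{D_0}$ at $z$ differ by integer combinations of roots killed by $z$.

Choose a minimizer $z$ for which the roots killed by $z$ span a subspace of $V^*$ of largest dimension. Suppose some nonzero $\xi\in V$ kills them all. Moving along ξ keeps the value constant until a break point of $h_{D_0}$ or a new wall of $\Pi_D$ is reached. There a root not killed by ξ vanishes. If neither occurs, we can move to any point where such a root vanishes. Both cases contradict the choice of $z$.

So $z$ kills a sublattice, generated by $(g-1)\Gamma$ and some roots, whose image in $\mathbb Z\Phi$ has finite index. There are finitely many possible images. If $N$ is divisible by all their indices, then $z(\Gamma)\subset\frac1N(\mathbb Z+t\mathbb Z)$. Hence $c,k\in\frac1N\mathbb Z$.

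Finally, $D\cap U_{1/2}$ is the convex set where $x(v)<0$ for all nonzero $v\in\mathcal V_D$. If it is nonempty, the minimum is 0 for small $t$. Conversely, suppose $h_D(z)=0$ with $z\in\Pi_D\cap X_t$ and $t>0$. Then $x=z-ty\in\overline R$ satisfies these strict inequalities, and so does a nearby point of $R$. ∎

Let ${}^*\mathbb R$ be a nonprincipal ultrapower of ℝ indexed by ℕ, and fix a positive infinitesimal ε. We use two properties of this field. Statements about finitely many linear inequalities transfer from ℝ. Also, it is *countably saturated*: countably many such conditions have a common solution if every finite subfamily does.

A *probe* is an invariant homomorphism $q:\Gamma\to{}^*\mathbb R$ with finite values such that $q(\delta)=1$ and $q(\delta')=\varepsilon$. Put
$$f(D)=c+\varepsilon k.$$
The linear program above has a minimizer of the form $z_0+tz_1$ for small $t>0$. So $f(D)$ is the minimum of $h_D$ over the probes in $\Pi_D$.

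By (2), $f$ is order preserving. By Lemma 4.1, its values are well ordered, and
$$U_{1/2}\simeq\Sigma_{\le0},\qquad\text{where }\Sigma_{\le a}=\{D\in\Sigma:f(D)\le a\}.\tag{3}$$

## 5. The strata seen by one probe

For a probe $q$ put $\Sigma_q=\{D\in\Sigma:q\in\Pi_D\}$. By (2), $h_D(q)$ is constant on each component of $\Sigma_q$.

Say that $D\in\Sigma_q$ *descends* if $f(D)<h_D(q)$. Equivalently, some $\eta\in V$ satisfies
$$\eta(v)<0\ \text{ for all $q$-maximal }v\in\mathcal V_D,\qquad\eta(\alpha)\ge0\ \text{ for }\alpha\in\Delta_D^+\cap\ker q.\tag{4}$$

**Proposition 5.1.** *Every component Θ of $\Sigma_q$ is contractible. Its subposet $\Theta^\downarrow$ of descending strata is empty or contractible.*

**Proposition 5.2.** *Let $q$ range over the probes minimizing $h_D$ on $\Pi_D$. Whether the component of $D$ in $\Sigma_q$ contains a descending stratum does not depend on $q$.*

### Blocks

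Put $J=\Delta\cap\ker q$. Since $q$ is injective on $\Gamma_0$, this is a finite simply laced root system, and it is stable under $g$.

Every $\alpha\in J$ is nonzero on $V$. Otherwise the sum of its orbit would be isotropic, so it would lie in $\Gamma_0\cap\ker q=0$, contradicting (G1). By (G2), each $g$-orbit in $J$ therefore consists of orthogonal roots.

The hyperplanes of $J$ in $Y$ have nonempty intersection $Y_J$. Each chamber determines a $g$-stable base $\{\alpha_j\}_{j\in I}$ of $J$. The faces of the chamber correspond to the $g$-stable subsets $L\subset I$. All subsets of $I$ below are $g$-stable.

For a facet $G$, the regions $R$ with $q\in\Pi_{R\times G}$ correspond to the $g$-stable positive systems in $J\cap\Delta_G$. Thus $R\times G$ determines a face of the $J$-arrangement together with an adjacent chamber. This is a cell of its Salvetti complex [Sal]. The sets $R\times G$ lying over the faces of one cell correspond to the facets in a convex open subset of $Y$, so their poset is contractible.

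The strata of $\widetilde M$ with $q\in\Pi_D$ therefore fall into *blocks*, which are the cells of a covering of that Salvetti complex. We call its vertices *rooms*.

A block is a pair $(\beta,L)$, with β a room and $L\subset I$. It has one stratum over each facet in the face $L$ of the chamber of β, and on it $x(\alpha_j)>0$ for $j\in L$. For an orbit $O\subset I$, direct the edge $(\beta,O)$ from β to its other end, which we denote $\beta O$. The closed cell $(\beta,L)$ is a convex polytope. Its faces containing β are the $(\beta,L')$ with $L'\subset L$. Each of its other vertices is reached from β by a directed path in the cell.

For a block $b$, let $Y(b)\subset Y$ be the union of the facets whose stratum in $b$ belongs to Σ. Call $b$ *admissible* if $Y(b)\neq\emptyset$. Admissible blocks form a subcomplex, because $U_0$ is open. For an admissible room β, let $K(\beta)$ be the union of the orbits $O$ for which $(\beta,O)$ is admissible.

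**Lemma 5.3.** *Let β be an admissible room.*

(a) *For each block $b$, the set $Y(b)$ is convex, and either all or none of the strata of $b$ in Σ descend.*

(b) *If $L\subset K(\beta)$, orthogonal projection onto $\{y:y(\alpha_j)=0\text{ for }j\in L\}$ maps $Y(\beta)$ into $Y(\beta,L)$.*

(c) *If β descends and $L\subset K(\beta)$, then $(\beta,L)$ descends.*

(d) *There is no infinite directed path of admissible edges.*

(e) *Suppose β does not descend. Suppose some $\eta\in V$ has $\eta(\alpha_j)<0$ for all $j\in K(\beta)$, and $h_D$ has derivative zero at $q$ in the direction η for some $D\in\Sigma$ in β. Then no room reached from β by a directed admissible path descends.*

We prove this in §6. First we deduce the propositions.

*Proof of Proposition 5.1.* Let $b$ be admissible. The strata of Σ in the faces of $b$ correspond to the facets in the open set $\bigcup_{b'\le b}Y(b')$. By (a) and openness, this set is star-shaped about any point of $Y(b)$. By Quillen's fibre lemma, $\Sigma_q$ is equivalent to the complex of admissible blocks. Likewise, the descending strata are equivalent to the subcomplex of descending blocks.

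By (d) and König's lemma, the directed admissible paths from a given room have bounded length. Call the largest length the *depth* of the room, and call rooms of depth zero *sinks*. Build the complex in order of depth. By (b), a room β of positive depth contributes the polytope $(\beta,K(\beta))$, attached along the union of its faces not containing β. The polytope deformation retracts onto that union. So every component is contractible and contains exactly one sink.

By (c), the same argument applies to the descending subcomplex. Hence $\Theta^\downarrow$ is contractible if the sink of Θ descends, and is empty otherwise. ∎

We record a consequence of (a) and (b). Let Ω be an open ball centred on $Y_J$, and say that a stratum is *over* Ω if its facet meets Ω. The projections in (b) preserve Ω. Therefore:

**(B)** Starting from a stratum of $\Sigma_q$ over Ω, one can follow any directed admissible path, and in particular reach the sink, through strata over Ω.

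*Proof of Proposition 5.2.* Call a minimizing probe *good* if the component of $D$ contains a stratum with $f<f(D)$. Let $q_u$, $u\in{}^*[0,1]$, be a segment of minimizing probes.

First compare $q=q_u$ with a point $q'=q+\rho v$ of the segment, where $v=\pm(q_1-q_0)$. By saturation we can take $\rho>0$ so small that $q'$ has the same sign as $q$ on all of $\Gamma\setminus\ker q$. Then $\Sigma_{q'}\subset\Sigma_q$, so $q$ is good if $q'$ is good.

Suppose $q'$ is not good, and let $\Theta'$ be the component of $D$ in $\Sigma_{q'}$. Use the blocks of $q$. If $v(\alpha_j)\ge0$ for all $j\in L$, then the strata of $(\beta,L)$ in Σ lie in $\Sigma_{q'}$. Start at a room meeting $\Theta'$ and follow admissible edges on which $v\ge0$. We stay in $\Theta'$. By (d) we reach a room β with $v(\alpha_j)<0$ for all $j\in K(\beta)$.

This room does not descend, and its height functions take the same value at $q$ and $q'$. So $v$ satisfies the conditions on η in (e). These form a finite rational system of linear inequalities, which therefore has a real solution. By (e), the sink does not descend. So $q$ is not good.

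It now suffices to compare *generic* parameters $u$, those with
$$\Delta\cap\ker q_u=J_0:=\Delta\cap\ker q_0\cap\ker q_1.$$
The probes $q'$ above are generic. Choose a ball Ω centred on $Y_{J_0}$ with $D$ over Ω. The roots that vanish somewhere in Ω form finitely many cosets of $\mathbb Z\delta$. Since probes have finite values, only finitely many of these roots have nonconstant sign on the segment.

These roots cut the segment into finitely many open intervals. On each interval, the part of $\Sigma_{q_u}$ over Ω is constant. By (B), goodness is constant among the generic parameters of each interval. The first comparison carries it across the endpoints. ∎

## 6. Proof of Lemma 5.3

### Reduction to real probes

A *real probe* is an element $z\in X_t$ with $t>0$ irrational. The definitions of §5 apply to it, with descent defined by (4).

Given a probe $q$ and a finite subset of Γ, there is a real probe with the same kernel as $q$ and the same signs on that subset. Indeed, the strict inequalities define a nonempty open subset of $\mathrm{Hom}(\Gamma/\ker q,\mathbb R)$. Take a generic point of it and rescale.

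So we can match $J$, all strata over a given ball, and descent for finitely many given strata. Thus (a), (b) and (c) follow from the real case. Then (B) holds for both kinds of probe, so (d) follows from the real case. Statement (e) then involves finitely many rooms over one ball, and it follows too.

From now on $q=z\in X_t$ is a real probe, and $t=-\cot\pi\theta$ with $\frac12<\theta<1$.

### The heart of a room

For $y$ in the chamber of a room β, the point $(z-ty)+iy$ lifts to the stratum of β over $y$. By Lemma 3.1, the categories
$$\mathcal D_\beta=\mathcal P(>\theta-1),\qquad\mathcal B_\beta=\mathcal P((\theta-1,\theta]),\qquad\mathcal C_\beta=\mathcal P(\theta)$$
at this point do not depend on $y$. The category $\mathcal C_\beta$ is the finite-length Serre subcategory of $\mathcal B_\beta$ on which $z=0$.

The classes of its simple objects are positive roots of $J$ that pair nonpositively with one another. By Lemma 3.2, every positive root is a sum of them. So there is exactly one simple object $S_j$ of class $\alpha_j$ for each $j\in I$, and there are no others. They form an ADE configuration.

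Fix $\xi\in V$ with all $\xi(\alpha_j)>0$. Take $y$ in the face of a block $(\beta,L)$, or in the chamber of a room $\beta O$. For small $s>0$, the point $(z+s\xi-ty)+iy$ lifts to the corresponding stratum. It is joined to the room β by a path along which $x+ty$ is constant. So the heart $\mathcal B^s=\mathcal P((\theta-1,\theta])$ is the same at both ends.

By (L), each object of $\mathcal B_\beta$ lies in $\mathcal B^s$ for small $s$, since factors of phase θ move to smaller phase. Applying this to cohomology objects gives:

**(H)** An object lies in $\mathcal B_\beta$ if and only if it lies in $\mathcal B^s$ for all small $s>0$. The same holds for $\mathcal D_\beta$ and $\mathcal P(>\theta-1)$.

When $E\in\mathcal D_\beta$, put $F=F_\beta=E_{\le\theta}\in\mathcal B_\beta$. For $y$ in the face $L$, we claim that
$$y\in Y(\beta,L)\iff E\in\mathcal D_\beta\ \text{ and }\ y(Q)>0\text{ for every nonzero quotient $Q$ of $F$ in }\mathcal B_\beta.\tag{5}$$

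If the stratum lies in $U_0$, then $E\in\mathcal D_\beta$ by (H). Each such $Q$ is a quotient of $F$ in $\mathcal B^s$ for small $s$. So its phases lie in $(0,\theta]$, and $y(Q)>0$.

Conversely, suppose $E\in\mathcal D_\beta$ but the stratum is not in $U_0$. The map $E\to Q=E_{\le0}\ne0$ is constant on the stratum. It makes $Q$ a quotient of $F$ in $\mathcal B^s$ for small $s$, hence in $\mathcal B_\beta$ by (H). Its phases lie in $(\theta-1,0]$, so $y(Q)\le0$. This proves (5).

By (1) and (2), for a stratum of $(\beta,L)$ in Σ, the derivative of $h_D$ at $z$ in a direction η pointing into $\Pi_D$ is
$$d_\beta(\eta)=\max\{\eta(F/T):T\subset F,\ T\in\mathcal C_\beta\}.\tag{6}$$
So the stratum descends exactly when $d_\beta(\eta)<0$ for some η with $\eta(\alpha_j)\ge0$ for all $j\in L$. Formulas (5) and (6) prove **(a)**.

### Proof of (b) and (c)

Let $Q\in\mathcal B_\beta$ satisfy $\mathrm{Hom}(Q,S_j)=0$ for $j\in L$. Let $Q_L$ be its quotient by the largest subobject whose composition factors are among the $S_j$, $j\in L$. There are no nonzero maps in either direction between $Q_L$ and these $S_j$. Serre duality gives the key inequality
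$$(\alpha_j,Q_L)=-\mathrm{ext}^1(S_j,Q_L)\le0\qquad(j\in L).\tag{7}$$
If $Q\neq0$, then $Q_L\ne0$.

Suppose $\mathrm{Hom}(F,S_j)=0$ for $j\in L$, and let $y\in Y(\beta)$. Its projection is $y'=y-\sum_{j\in L}c_j(\alpha_j,\cdot)$. Here $c_j\ge0$, because inverse Cartan matrices have nonnegative entries. So $y'$ lies in the face $L$. For every nonzero quotient $Q$ of $F$, (7) gives
$$y'(Q)=y'(Q_L)\ge y(Q_L)>0.$$
Hence $y'\in Y(\beta,L)$. Conversely, if $(\beta,O)$ is admissible, (5) shows that no $S_j$ with $j\in O$ is a quotient of $F$. This proves **(b)**, and also
$$K(\beta)=\bigcup\{O:\mathrm{Hom}(E,S_j)=0\text{ for all }j\in O\}.\tag{8}$$

Now suppose $d_\beta(\eta)<0$ and $L\subset K(\beta)$. Let $\eta'$ be the point nearest to η in the cone where all $\alpha_j$, $j\in L$, are nonnegative. Then $\eta'=\eta+\sum_{j\in L'}c_j(\alpha_j,\cdot)$ for some $L'\subset L$, with $c_j>0$ and $\eta'(\alpha_j)=0$ for $j\in L'$. For $Q=F/T$ as in (6),
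$$\eta'(Q)=\eta'(Q_{L'})\le\eta(Q_{L'})\le d_\beta(\eta)<0.$$
This proves **(c)**.

### Crossing an edge

Let $\beta'=\beta O$. Label its simple objects $S'_i$ so that $[S'_i]=\big(\prod_{j\in O}s_{\alpha_j}\big)\alpha_i$. The functional ξ is negative on $[S_i']$ for $i\in O$, and positive otherwise. By (L) and (H), $S'_j[-1]\in\mathcal B_\beta$ for $j\in O$, and $S_i'\in\mathcal B_\beta$ for $i\notin O$. In particular $S_j'=S_j[1]$ for $j\in O$.

Letting $s\to0$ shows that, in the room $\beta'$, the objects of $\mathcal B_\beta$ have phases in $[\theta-1,\theta]$. An object of $\mathcal D_\beta$ has a factor of phase $\theta-1$ there exactly when it maps nontrivially to some $S_i'[-1]$. This is impossible for $i\notin O$. Hence:

**(T)** An object $A$ of $\mathcal D_\beta$ (respectively $\mathcal B_\beta$) lies in $\mathcal D_{\beta'}$ (respectively $\mathcal B_{\beta'}$) if and only if $\mathrm{Hom}(A,S_j)=0$ for all $j\in O$.

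Put $\Psi=\prod_{j\in O}T_{S_j}^{-1}$. Then $\Psi S_j=S_j[1]$ for $j\in O$. For $i\notin O$, the object $\Psi S_i$ is the universal extension of $S_i$ by the $S_j$, $j\in O$. By (T) it lies in $\mathcal C_{\beta'}$, and its class is a simple root. Therefore
$$S_i'=\Psi S_i\qquad\text{for all }i\in I.\tag{9}$$

### Proof of (d)

Let $S$ be the sum of the simple objects of the initial room. Since $E$ is a generator, there is an $m\ge0$ such that $S[m]\in\mathcal D_{\beta'}$ whenever $E\in\mathcal D_{\beta'}$.

By (9), a directed path of length $r$ ends at a room whose simple objects have sum $T_\gamma^{-1}S$, for a positive braid γ of length at least $r$. If that room is admissible, then $\mathrm{Hom}(S[m],T_\gamma^{-1}S[d])=0$ for $d<0$. By Serre duality, $\mathrm{Hom}(S,T_\gamma S[p])=0$ for $p>m+2$.

By (BT), the part of γ in each irreducible component of $J$ has at most $m$ Garside factors. This bounds $r$.

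### Proof of (e)

Since β does not descend, $d_\beta\ge0$ on $V$. So some rational convex combination of the classes in (6) is killed by $V$. Clearing denominators gives an object
$$Q=F^\nu/T_0,\qquad T_0\in\mathcal C_\beta,\quad\nu\ge1,$$
whose class is killed by $V$. We show that $Q$ persists along directed admissible paths.

Filtering by the summands of $F^\nu$ and using $d_\beta(\eta)=0$, we obtain
$$\eta(F^\nu/T)\le0\qquad\text{for every }T\subset F^\nu\text{ in }\mathcal C_\beta.\tag{10}$$

Let $K_0$ be the union of the orbits $O$ with $\mathrm{Hom}(Q,S_j)=0$ for all $j\in O$. It contains $K(\beta)$. We claim that $\eta(\alpha_j)\le0$ for $j\in K_0$. On $K(\beta)$ this is assumed. Any other orbit in $K_0$ contains an $i$ such that $S_i$ is a quotient of $F$. Then $Q\oplus S_i$ is a quotient of $F^\nu$, and (10) gives $\eta(\alpha_i)\le0$. The claim follows, since η is $g$-invariant.

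Write $Q_{K_0}=Q/T$. By (10), $\eta(T)\ge0$. So η vanishes on every composition factor of $T$. Let $K_2$ be the union of the orbits of these factors, and put $K_1=K_0\setminus K_2$. Then $K(\beta)\subset K_1$.

For an orbit $O\subset K_1$, the functional $\sum_{j\in O}(\alpha_j,\cdot)$ lies in $V$, so it kills $[Q]$. By (7), and because distinct simple roots pair nonpositively,
$$0\ge\sum_{j\in O}(\alpha_j,Q/T)=-\sum_{j\in O}(\alpha_j,T)\ge0.$$
So every term vanishes. It follows that $K_1$ is orthogonal to $K_2$, and that the following statements hold in the room β:

1. $Q$ is a quotient of $F^\nu$ by an object of $\mathcal C_\beta$.
2. $\mathrm{Hom}(Q,S_j[k])=0$ for all $j\in K_1$ and all $k$.
3. Each orbit in $K_2$ contains an $i$ with $\mathrm{Hom}(E,S_i)\ne0$.
4. Each orbit outside $K_0$ contains an $i$ with $\mathrm{Hom}(Q,S_i)\ne0$.

Keep $Q,K_0,K_1,K_2$ fixed. We check that these statements pass across any admissible edge $(\beta,O)$. By (8) and statements 1, 3 and 4, we have $O\subset K_1$. So Ψ fixes $Q$ and every $S_i$ with $i\in K_2$. By (9), statements 2, 3 and 4 hold in $\beta'=\beta O$.

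For statement 1, let $A\in\mathcal D_\beta$ be the fibre of $E^\nu\to Q$. For $j\in O$, both $\mathrm{Hom}(E,S_j)$ and $\mathrm{Ext}^1(Q,S_j)$ vanish, so $\mathrm{Hom}(A,S_j)=0$. By (T), $A\in\mathcal D_{\beta'}$ and $Q\in\mathcal B_{\beta'}$. So $Q$ is a quotient of $F_{\beta'}^\nu$. The kernel has $z=0$, because $z(F_{\beta'})=z(F_\beta)$ by (2). It therefore lies in $\mathcal C_{\beta'}$.

In any room $\beta'$ where statement 1 holds, $\nu\,d_{\beta'}(\eta')\ge\eta'(Q)=0$ for all $\eta'\in V$. Such a room does not descend. This proves **(e)** and completes the proof of Lemma 5.3. ∎

## 7. Passing a critical value

Call an inclusion *split* if it is injective on components and is an integral homology isomorphism from each component to the component containing it. This property is preserved by composition and by increasing unions of the target.

**Lemma 7.1.** *Let $\Sigma''\subset\Sigma'$ be subposets of Σ. For $D\in\Sigma'$, let $P_D$ be a nonempty set of probes defined by finitely many weak linear inequalities, with $P_{D'}\subset P_D$ whenever $D\le D'$. Write $\Sigma'(q)=\{D\in\Sigma':q\in P_D\}$, and similarly for other subposets. If $H_*(\Sigma'(q),\Sigma''(q))=0$ for every probe $q$, then $H_*(\Sigma',\Sigma'')=0$.*

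*Proof.* All homology in this proof is relative to the part lying in $\Sigma''$. A given class is supported on a finite subposet $\Sigma^0$. Intersect all $P_D$ with a cube of real size that meets $P_D$ for each $D\in\Sigma^0$, and discard the $D$ for which the intersection is empty.

Given a finite $\Sigma^i$ and a probe $q$ in the cube, there is a finite $\Sigma^{i+1}\supset\Sigma^i$ such that
$$H_*(\Sigma^i(q))\to H_*(\Sigma^{i+1}(q))$$
is zero. For fixed $\Sigma^{i+1}$, this condition on $q$ is a finite Boolean combination of linear inequalities. There are countably many finite subposets, so by saturation one finite $\Sigma^{i+1}$ works for all $q$. Construct $\Sigma^0\subset\dots\subset\Sigma^{d+1}$ in this way, where $d=\dim V$.

Triangulate the cube so that each $P_D$ with $D\in\Sigma^{d+1}$ is a subcomplex. This is possible by transfer, and these subcomplexes are acyclic. Form the double complex generated by pairs consisting of a chain $D_0<\dots<D_r$ in $\Sigma^i$ and a simplex $\tau\subset P_{D_r}$, modulo chains in $\Sigma''$. By acyclicity, it computes $H_*(\Sigma^i)$.

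Filter it by $\dim\tau$. The first page is $\bigoplus_\tau H_*(\Sigma^i(q_\tau))$, where $q_\tau$ is the barycentre of τ. Each inclusion $\Sigma^i\subset\Sigma^{i+1}$ is zero on this page, so it lowers the filtration on homology. The composite of $d+1$ inclusions is therefore zero. ∎

**Proposition 7.2.** *Every inclusion $\Sigma_{\le a}\subset\Sigma$ is split.*

*Proof.* The values of $f$ are well ordered. By transfinite induction, it suffices to treat $\Sigma_{<a}\subset\Sigma_{\le a}$.

Call a stratum $D$ with $f(D)=a$ *bad* if, for a minimizing probe $q$, its component in $\Sigma_q$ has no descending stratum. By Proposition 5.2, the choice of $q$ does not matter.

Suppose $D\le D'$ in $\Sigma_{\le a}$ and one of them is bad. A minimizing probe for $D'$ then minimizes for both, and shows that both are bad. So the bad strata form a union of components of $\Sigma_{\le a}$. Let $\Sigma'$ be the union of the other components.

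Put $\Sigma''=\Sigma_{<a}$ and $P_D=\{q\in\Pi_D:h_D(q)\le a\}$. Then $\Sigma'(q)$ is a union of components Θ of $\Sigma_q$. If the height at $q$ on Θ is less than $a$, then $\Theta\subset\Sigma''$. If it equals $a$, then $\Theta\cap\Sigma''=\Theta^\downarrow$, which is nonempty because Θ contains no bad stratum.

By Proposition 5.1, the relative homology vanishes in both cases. Lemma 7.1 gives $H_*(\Sigma',\Sigma_{<a})=0$. ∎

By (3), $U_{1/2}\subset U_0$ is split. Shifting all phases by a half-integer multiplies $Z$ by a power of $i$. This only changes the basis $\delta,\delta'$ of $\Gamma_0$, so §§4–7 apply unchanged. Hence $U_{\theta+1/2}\subset U_\theta$ is split for every half-integer θ, and so $U_0\subset\widetilde M$ is split. Since $\widetilde M$ is connected, we obtain:

**Corollary 7.3.** *For every generator $E$, each nonempty $\Sigma_{\le a}$ is connected and has the homology of $\widetilde M$.*

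## 8. Proof of Theorems 2.1 and D

We choose $E$ so that some $\Sigma_{\le a}$ has an isolated point.

After conjugating $g$ by the affine Weyl group, we may assume that an open facet $G_0$ of $Y$ lies in the closed alcove $\{y(C_i)\ge0\text{ for all }i\}$. Let $I^+$ be the set of $i$ with $y(C_i)>0$ on $G_0$. For the other $i$, $y(C_i)$ vanishes on all of $Y$.

The family of slope stability conditions extends over $X\times G_0$, because adding this set to its domain gives a convex subset of $M$. Choose the lift $\widetilde M\to\mathrm{Stab}^\circ$ so that a stratum $D_0$ maps to this extension. On $D_0$, the sheaves $\mathcal O_{C_i}(k)$ with $i\in I^+$ are semistable, with phases in $(0,1)$.

Choose $k$ so large that the sheaves $L_i=\mathcal O_{C_i}(-k)$ satisfy $x(L_i)>0$ for all $i$ at some $x\in X$. Put $L_i'=L_i(-1)$, which has class $[L_i]+\delta$. Let $E_0$ be a shift of the generator $\bigoplus_i(\mathcal O_{C_i}\oplus\mathcal O_{C_i}(-1))$ with all phases greater than 1 on $D_0$. Take
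$$E=E_0\oplus\bigoplus_{i\in I^+}(L_i\oplus L_i')^{m_i}.$$
Then $D_0\in\Sigma$, and
$$h_{D_0}(q)=\sum_{i\in I^+}m_i\Big(\max\big(0,q(L_i)\big)+\max\big(0,q(L_i)+1\big)\Big).$$
The class $\sum_{i\in I^+}m_i[L_i]$ is killed by $V$. So the minimum $a=f(D_0)$ is attained exactly where $q(L_i)\ge0$ for all $i\in I^+$.

The stratum $D_0$ is minimal in Σ. Suppose that some $D>D_0$ lies in $\Sigma_{\le a}$. By (2), some $q\in\Pi_D$ has $q(L_i')\ge1$ for all $i\in I^+$. The facet of $D$ is a proper face of $G_0$, so $y(L_i')=0$ on $D$ for some $i\in I^+$. Since $q\in\Pi_D$, we must have $x(L_i')>0$ on $D$. Then $L_i'$ has phase 0 on $D$, contradicting $D\subset U_0$.

So $D_0$ is isolated in $\Sigma_{\le a}$. By Corollary 7.3, $\Sigma_{\le a}=\{D_0\}$ and $\widetilde M$ is acyclic. Being a simply connected manifold, $\widetilde M$ is contractible. This proves Theorem 2.1, and hence **Theorem A**.

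Now take $g=1$. Every stratum with the same image in $\mathrm{Stab}^\circ$ as $D_0$ also has $f=a$, so it equals $D_0$. The covering $\widetilde M\to\mathrm{Stab}^\circ$ therefore has degree one. This proves **Theorem D**. ∎

## 9. Proof of the corollaries

*Proof of Corollary B.* The space 𝒳 has coordinates $(\tau,p,u)\in\mathbb H\times\mathfrak h\times\mathbb C$, where ℍ is the upper half-plane. The reflection hyperplanes do not involve $u$, and for fixed τ they form an elliptic reflection arrangement in 𝔥.

Let $M'$ be the complement for $\tau=i$. The ℝ-linear maps $1\mapsto1$, $\tau\mapsto i$ give a homeomorphism $\mathcal X\cong\mathbb H\times M'\times\mathbb C$. By Theorem A, $\mathcal X/\widetilde W$ is a finite-dimensional $K(\mathcal A,1)$. So 𝒜 is torsion-free.

The quotient $\mathcal A/\langle X_\delta\rangle$ is the orbifold fundamental group of $M'/\overline W$, where $\overline W$ is the crystallographic group by which $\widetilde W$ acts on 𝔥. Let $T\subset\overline W$ be the translation lattice. Then $M'/T$ is the complement of an ample divisor in an abelian variety of dimension $n$. So it has the homotopy type of a finite complex of dimension at most $n$, and it is aspherical.

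Hence 𝒜 has a finite-index subgroup of cohomological dimension at most $n+1$. By Serre's theorem, $\mathrm{cd}\,\mathcal A\le n+1$. Equality holds because 𝒜 contains the affine root lattice $\mathbb Z^{n+1}$.

Compute $\chi(M'/T)$ by inclusion–exclusion. Only zero-dimensional intersections contribute, and each contributes a nonzero Möbius number of sign $(-1)^n$. So $\chi(M'/T)\ne0$. By Gottlieb's theorem [G], a finite aspherical complex with nonzero Euler characteristic has centreless fundamental group.

The group $\overline W$ is centreless. So a central element of $\mathcal A/\langle X_\delta\rangle$ lies in $\pi_1(M')\subset\pi_1(M'/T)$, and is therefore trivial. ∎

*Proof of Corollary C.* Looijenga [L] identifies the discriminant complement of $\widetilde E_n$, over a small disc of moduli, with the part of $\mathcal X/\widetilde W$ of type $E_n^{(1)}$ lying over a disc in ℍ. The $\mathbb C^*$-action has positive weights transverse to the modulus, so this space is homotopy equivalent to the local discriminant complement. It is covered by $\text{disc}\times M'\times\mathbb C$, which is aspherical by Theorem A. ∎
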